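# Limit cycles and chaos in the renormalization group flow of a reflection positive Fermionic field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** I construct interacting Fermionic quantum field theories in 1+1 dimensions which are translation invariant and reflection positive, and whose exact renormalization group flow is periodic or chaotic, with small couplings at all scales. More generally, every flow without fixed points on a closed manifold occurs, up to an arbitrarily small $C^1$ error. The free part is a Lorentz invariant long-range propagator, and the interaction is local and Hermitian but not Lorentz invariant. Unitarity alone therefore does not make the renormalization group irreversible.

## 1. Introduction

The effective interaction $\mathcal V_t$ of a Fermionic field theory at length scale $e^t$ evolves by Polchinski's equation [Pol]
$$\partial_t\mathcal V_t=\Delta_{G_t}\mathcal V_t-\tfrac12Q_{G_t}(\mathcal V_t,\mathcal V_t).\tag{1.1}$$
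Here $\mathcal V_t$ is an even power series in a Grassmann field $\psi$, taken modulo constants. The operator $\Delta_G$ contracts two fields with the propagator $G$, and $Q_G(V,W)$ contracts a field of $V$ with a field of $W$. If $G_t(x)=e^{-2[\psi]t}G(e^{-t}x)$, the rescaled potential
$$V_t=D_t\mathcal V_t,\qquad (D_tV)(\psi):=V\big(e^{-[\psi]t}\psi(e^{-t}\,\cdot)\big),$$
obeys an autonomous equation, the renormalization group (RG) flow.

Wilson suggested that RG flows could have limit cycles [Wi], and Wilson and Kogut raised the possibility of chaos [WK]. Morozov and Niemi asked for either examples or new no-go theorems [MN]. For local, unitary, Lorentz invariant theories in two to four dimensions the answer is negative, because some function decreases along the flow [Za, CH, KS]. Those proofs use Lorentz invariance, which many-body systems generally lack. Can a unitary, translation invariant field theory have a bounded RG flow which cycles, or is chaotic?

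I show that it can. The construction starts from Greenblatt's treatment of the fixed point problem for (1.1) [Gr]. He measures kernels by duality against differentiable test functions, so that subtracting a local part improves scaling without any change of representation. He then expresses the irrelevant part in terms of the local part, which leaves a finite-dimensional problem. I apply this scheme to whole trajectories, and add two ingredients.

The first is a mechanism for recurrence which is compatible with positivity. In two dimensions a current–current interaction renormalizes a mass vertex at one loop, but a current vertex receives no such correction. Products of a mass and a current are Hermitian, and they couple running constants in one direction only. This turns out to be enough to produce any Lotka–Volterra system.

The second is a proof that the resulting Schwinger functions are reflection positive. It rests on showing that a cut along the reflection line is irrelevant.

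Section 2 states the result. Sections 3–5 reduce (1.1) to an ordinary differential equation, and Section 6 analyzes its leading part. Section 7 treats correlation functions and positivity, and Section 8 completes the proof.

Let me compare this with earlier work. The closest field theory results give up unitarity. Jepsen, Klebanov and Popov found perturbative limit cycles for a non-integer number of fields [JKP], and Bosschaert, Jepsen and Popov gave evidence for chaos in the same way [BJP]. Perturbative cycles also appear after averaging over quenched disorder [YM], and chaos occurs on hierarchical lattices [MBK], which are not translation invariant.

The known unitary cycles are of a different kind. In the Efimov effect and related models [Ef, GW, BL] a coupling passes through infinity in each period. The cycles once proposed in unitary four-dimensional theories are fixed points up to a rotation of the fields [FGS], and recent work establishes a gradient formula for multiscalar theories to all orders [Re]. Swingle showed that entanglement need not decrease along non-relativistic flows [Sw], but did not produce recurrence. I know of no earlier bounded cycle or chaotic orbit in a reflection positive, translation invariant field theory.

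Several tools are borrowed. The propagator is that of Gawędzki and Kupiainen [GK], and the long-range strategy follows [GK, GMR, GMRS]. In place of the tree expansion of [Gr] I evaluate potentials on bounded operator-valued fields, an idea due to Duch [Du] and building on [DFG]. The center manifold argument is standard [Va]. Appendix A is in the tradition of realization theorems for vector fields [Po, KV].

## 2. The model under consideration

Let $x=(x^0,x^1)\in\mathbb R^2$ and $z=x^0+ix^1$. The field has $N$ Majorana components. A real symmetric matrix $\gamma$ with $\gamma^2=1$ divides them into right and left movers, with projections $\Pi_\pm=(1\pm\gamma)/2$. Let $\mathbb E$ be the Gaussian expectation with covariance
$$P_\infty(x)=|z|^{-\varepsilon}\Big(\frac{\Pi_+}{z}+\frac{\Pi_-}{\bar z}\Big),\qquad [\psi]=\frac{1+\varepsilon}2,\qquad 0\le\varepsilon\le\tfrac1{20}.$$
At $\varepsilon=0$ this describes free massless Fermions.

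Let $\Theta$ be the antilinear, order-reversing map with $\Theta\psi_a(x^0,x^1)=\psi_a(-x^0,x^1)$. A functional $S$ is *reflection positive* if $S[A\,\Theta A]\ge0$ for every polynomial $A$ in fields supported in $x^0>0$. This is the Euclidean form of unitarity [OS].

The expectation $\mathbb E$ is reflection positive. Indeed, for $x^0>0$ the function $z^{-1-\varepsilon/2}\bar z^{-\varepsilon/2}$ is a positive superposition of exponentials $e^{-sz-s'\bar z}$. This gives positivity for linear $A$, and the pairings of Wick monomials are Gram determinants.

Fix a smooth real radial function $\varrho$, supported in the unit disc, with integral one and vanishing moments of orders $1,\dots,20$. Put
$$P=\varrho*\varrho*P_\infty,\qquad G=(2[\psi]+x\cdot\nabla)P,$$
so that $P=\int_0^\infty G_s\,ds$. Both functions are smooth and odd, and $G$ and its derivatives are $O(|x|^{-22})$. By rotation covariance $P=\varphi(|x|)P_\infty$, where $\varphi$ is real, $\varphi(0)=0$ and $\varphi(\infty)=1$.

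The bare interactions are the local potentials
$$[\lambda,\zeta]=\int\Big(\lambda(\psi(x))+\sum_\mu\psi^T\zeta^\mu\partial_\mu\psi(x)\Big)d^2x\tag{2.1}$$
which are invariant under $\Theta$. Here the $\zeta^\mu$ are symmetric matrices and $\lambda$ is a homogeneous quartic polynomial, which invariance forces to be real.

A solution of (1.1) defines Schwinger functions as follows. Write $\mathcal V_t(\psi)=\sum_k\mathcal V_{t,k}[\psi^{\otimes k}]$ and let $\Gamma_k=\lim_{t\to\infty}\mathcal V_{t,k}$. Take Schwartz functions $f_i$ of integral zero and auxiliary Grassmann variables $\vartheta_i$. Put $\psi(f)=\sum\vartheta_i\psi(f_i)$ and $\phi=\mathbb E[\psi(\cdot)\psi(f)]$, which is $O(|x|^{-2-\varepsilon})$. Then
$$S[e^{\psi(f)}]:=\mathbb E[e^{\psi(f)}]\,\exp\Big(-\sum_k\Gamma_k[\phi^{\otimes k}]\Big).\tag{2.2}$$

**Theorem 1.** *Let $F$ be a smooth vector field without zeros on a closed connected manifold $\mathcal M$, and let $\delta>0$. There are $N$, $\gamma$, constants $c,\varepsilon_0>0$, and a continuous injective map $v$ from $\mathcal M$ to the real quartic polynomials, with the following property.*

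*For each $\varepsilon\in(0,\varepsilon_0]$ there is a $C^1$ vector field $F_\varepsilon$ with $\|F_\varepsilon-F\|_{C^1}<\delta$ such that, writing $m_t$ for the flow of $c\varepsilon F_\varepsilon$:*

1. *There is a continuous injective family $V(m)$, $m\in\mathcal M$, of potentials of size $O(\varepsilon)$ such that $t\mapsto V(m_t)$ is an orbit of the RG flow for all $t\in\mathbb R$.*
2. *Each orbit defines translation invariant Schwinger functions $S^m$ by (2.2). They depend continuously on $m$, and the dilation $\psi\mapsto e^{[\psi]t}\psi(e^t\cdot)$ takes $S^m$ to $S^{m_t}$.*
3. *Each $S^m$ is reflection positive. It is a limit of normalized functional integrals with covariance $P_\infty$ and cut-off interactions of the form (2.1).*
4. *As $\varepsilon\to0$, $\varepsilon^{-1}\Gamma^m_4$ converges to the kernel of $[v(m),0]$ on products of Schwartz functions, uniformly in $m$.*

**Corollary 2.** *There is an interacting, reflection positive, translation invariant theory which is invariant under a nontrivial discrete group of dilations but not under all dilations. There is also a family of such reflection positive theories on whose parameter space dilations act by an Anosov flow, with positive entropy and dense periodic orbits.*

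*Consequently, no function on reflection positive, translation invariant theories decreases strictly along every non-constant RG orbit.*

## 3. Norms and basic estimates

Constants denoted $C$ may depend on $N$ and $\varrho$, but not on $\varepsilon$.

### 3.1 Test functions

Let $f$ be a smooth function of $n$ points and $n$ indices, with scalar or operator values. Let $\bar f(\mathbf x)$ be the largest norm of its components and their derivatives of order at most two in each point. With $\langle\mathbf x\rangle=1+\operatorname{diam}\mathbf x$, put
$$|f|_{p,\omega}=\int\omega(y)\sup_{|x_1-y|\le1}\langle\mathbf x\rangle^{-p}\bar f(\mathbf x)\,d^2y.\tag{3.1}$$
Until Section 7, $p=10$ and $\omega=1$.

A *potential* is a sequence of antisymmetric distributions $V_n$, with $n\geq 2$ even, whose dual norms $\|V_n\|$ are finite. By antisymmetry any argument can play the role of $x_1$. Each $V_n$ extends to the closure of $C_c^\infty$, which contains all test functions used below. By taking matrix elements, it acts on operator-valued functions with the same bound.

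### 3.2 Bounded fields

Call $\Psi$ *admissible* if the $\Psi_a(x)$ are odd, mutually anticommuting operators on a graded separable Hilbert space, smooth in $x$, with
$$\|A^*A+AA^*\|\le\kappa^2\qquad\text{for }A=\partial^\alpha\Psi_a(x),\ |\alpha|\le2.$$
In particular $\|A\|\le\kappa$.

**Lemma 3.** *For a suitable $\kappa$ and each $t\in(0,\infty]$ there is an admissible field $\xi_t$ on Fock space whose vacuum expectations are Gaussian with covariance $\int_0^tG_s\,ds$. If $\Psi$ is admissible, so is*
$$\Psi_t=e^{-[\psi]t}\Psi(e^{-t}\cdot)\otimes1+(\text{parity})\otimes\xi_t .$$

*Proof.* Splitting $\hat G$ into two factors of size $|\hat G|^{1/2}$ writes the covariance as a bilinear pairing $(\tilde u_x,u_y)$ in $L^2(ds\,dk)\otimes\mathbb C^N$. The squared norms of these vectors and of their first two derivatives are at most
$$C\int_0^te^{-2[\psi]s}ds\int(1+|k|)^4|\hat G(k)|\,dk\le\tfrac12\kappa^2(1-e^{-2[\psi]t}).$$
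With complex-linear annihilation and creation operators, set
$$\xi_t(x)=2^{-1/2}\big(a(\tilde u_x\oplus u_x)+a^\dagger(u_x\oplus-\tilde u_x)\big).$$
Its two-point function is the given antisymmetric covariance, so these operators anticommute. For them $A^*A+AA^*\le\kappa^2(1-e^{-2[\psi]t})$.

The two summands of $\Psi_t$ anticommute with each other and with each other's adjoints. Hence their contributions to $A^*A+AA^*$ add, and the total is at most $\kappa^2$. ∎

Define
$$V^{(n)}(\Psi)[f]=\sum_{k}\binom{n+k}{n}V_{n+k}[\Psi^{\otimes k}\otimes f],\qquad\|V\|_n=\sup_{\Psi,\ |f|\le1}\|V^{(n)}(\Psi)[f]\|,$$
where $\Psi$ is admissible and $f$ takes values in the operators on the same space. Then $\|V_n\|\le\|V\|_n$. Conversely, for $r>\kappa$,
$$\|V_n\|\le r^{-n}\ \ \forall n\quad\Longrightarrow\quad\|V\|_n\le r(r-\kappa)^{-n-1}.\tag{3.2}$$
For a constant $R\ge4\kappa$, fixed in Section 7.2, let
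$$\|V\|=\sup_{n\ge1}n^3R^n\|V\|_n,\qquad\|V\|'=\sup_{n\ge1}n^2R^n\|V\|_n.$$
These norms are complete. Since $R>2\kappa$, all rearrangements of series below are absolutely convergent.

The linear part of the RG flow is the semigroup $U_tV=D_t\langle V(\cdot+\xi_t)\rangle$, where $\langle\cdot\rangle$ is the vacuum expectation. The *Wick coefficients* $w_n(V)=\langle V^{(n)}(\xi_\infty)\rangle$ vanish for odd $n$, and satisfy $w_n(U_tV)=D_tw_n(V)$. Write $\mathcal N=-\frac12Q_G$.

**Lemma 4.** *For $n\ge1$ and $t\ge0$:*

- (a) $\|\mathcal N(V,W)\|_n\le C\sum_{j+k=n+2}jk\,\|V\|_j\|W\|_k$;
- (b) $\|U_tV\|_n\le e^{(2-n[\psi])t}\|V\|_n$;
- (c) $\|V\|_n\le\|w_n(V)\|+2(n+1)\kappa\|V\|_{n+1}$.

*Proof.* (a) By the Leibniz rule, $Q_G(V,W)^{(n)}(\Psi)$ is the antisymmetrization of $\sum\pm jk\,V^{(j)}(\Psi)\,G\,W^{(k)}(\Psi)$. The two factors commute up to a sign, so we may assume that $x_1$ belongs to the first.

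Apply the second factor to $(s',\mathbf y')\mapsto G(s-s')f(\mathbf x',\mathbf y')$, with $s'$ as its distinguished point, and call the result $H(s,\mathbf x')$. Since
$$\langle\mathbf x',\mathbf y'\rangle\le\langle s,\mathbf x'\rangle\langle s,s'\rangle\langle s',\mathbf y'\rangle,$$
the decay of $G$ gives
$$\langle s,\mathbf x'\rangle^{-p}\bar H\le C\|W\|_k\sup_{\mathbf y'}\langle\mathbf x',\mathbf y'\rangle^{-p}\bar f.$$
Thus $|H|\le C\|W\|_k|f|$, and we apply the first factor to $H$.

(b) The operator $(U_tV)^{(n)}(\Psi)[f]$ is the partial vacuum expectation of $e^{-n[\psi]t}V^{(n)}(\Psi_t)[f(e^{-t}\cdot)\otimes1]$. Use Lemma 3 and $|f(e^{-t}\cdot)|\le e^{2t}|f|$.

(c) We have
$$V^{(n)}(\Psi)[f]-V_n[f]=(n+1)\int_0^1V^{(n+1)}(s\Psi)[\Psi\otimes f]\,ds.$$
Use this once for $\Psi$ and once for $\xi_\infty$. ∎

Since $\sum_{j+k=n+2}j^{-2}k^{-2}\le Cn^{-2}$, part (a) gives
$$\|\mathcal N(V,W)\|'\le C\|V\|\,\|W\|.\tag{3.3}$$

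A curve is called continuous if it is locally bounded and each kernel is continuous as a distribution. Integrals of curves are taken one test function at a time. For continuous curves, (1.1) is equivalent to
$$V_t=U_{t-s}V_s+\int_s^tU_{t-r}\,\mathcal N(V_r,V_r)\,dr,\qquad s\le t,\tag{3.4}$$
as one sees by differentiating $U_{t-r}V_r$ term by term in the unscaled variables.

## 4. Marginal and irrelevant parts

Let $\mathcal G$ be a compact group of orthogonal matrices, each of which commutes or anticommutes with $\gamma$. Those of the second kind act together with $x^1\mapsto-x^1$, so that $\mathcal G$ preserves all the covariances. Let $\mathcal G_0$ be the subgroup commuting with $\gamma$. I assume:

**(S)** Every matrix commuting with $\mathcal G_0$ is symmetric.

The two-point kernel of a $\mathcal G_0$-invariant potential is then symmetric in its indices, and hence antisymmetric in its points. In particular there are no mass terms.

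Let $\mathcal X$ be the real Banach space of potentials with $\|V\|<\infty$ which are invariant under translations, $\mathcal G$ and $\Theta$. Let $\mathcal E$ be the finite-dimensional space of those $u=(\lambda,\zeta)$ for which $[u]\in\mathcal X$.

Define $\pi:\mathcal X\to\mathcal E$ by letting $\lambda$ be the integral of $w_4$ over relative positions, and $\zeta$ the first moment of $w_2$. Since $P(0)=0$, local potentials are already Wick ordered. Hence
$$\pi[u]=u,\qquad U_t[u]=[e^{tL}u],\qquad\pi U_t=e^{tL}\pi,\qquad L(\lambda,\zeta)=(-2\varepsilon\lambda,-\varepsilon\zeta).$$
Write $\mathcal IV=V-[\pi V]$. For curves put $\|V\|_{[\sigma]}=\sup_te^{-\sigma|t|}\|V_t\|$, and similarly for the primed norm.

**Lemma 5.** *We have $\|U_t\mathcal IV\|\le Ce^{-t/2}\|V\|$. Moreover the operator*
$$(\mathcal KJ)_t=\int_{-\infty}^tU_{t-s}\mathcal IJ_s\,ds$$
*satisfies $\|\mathcal KJ\|_{[\sigma]}\le C\|J\|'_{[\sigma]}$ for $|\sigma|\le\frac14$.*

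*Proof.* By Lemma 4(c), the norm is equivalent to $\|w_2\|+\|w_4\|+\sup_{n\ge5}n^3R^n\|V\|_n$. For $n\ge5$, Lemma 4(b) gives a factor $e^{-nt/10}$, whose time integral supplies the missing $1/n$. It remains to show that $\|D_tw_n\|\le Ce^{-t}\|w_n\|$ for $n=2,4$ when $\pi V=0$.

Let $f_t=f(e^{-t}\cdot)$ and $\mathcal Rf=f-f(x_1,\dots,x_1)$. For $n\le4$ and $p\ge1$,
$$\langle\mathbf x\rangle^{-p}\,\overline{\mathcal Rf_t}(\mathbf x)\le Ce^{-t}\sup_{y_1=e^{-t}x_1}\langle\mathbf y\rangle^{-p}\bar f(\mathbf y).\tag{4.1}$$
Indeed, every derivative brings a factor $e^{-t}$. For the undifferentiated function, use the mean value theorem if $\operatorname{diam}\mathbf x\le e^t$. Otherwise use $\langle e^{-t}\mathbf x\rangle\le2e^{-t}\langle\mathbf x\rangle$. Since $w_4[f_t]=w_4[\mathcal Rf_t]$, we get $\|D_tw_4\|\le Ce^{(1-4[\psi])t}\|w_4\|$.

For $n=2$, translation invariance gives $w_2[f]=k[g]$ for a distribution $k$, where $g(r)=\int f(y,y+r)\,dy$. Let $|g|_*$ be the supremum of $(1+|r|)^{-p}$ times the derivatives of $g$ of order at most four. Integration by parts gives $|g|_*\le C|f|$. Testing on $\varrho(x_1)g(x_2-x_1)$ gives $|k[g]|\le C\|w_2\|\,|g|_*$.

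Now $k$ annihilates constants by (S), and linear functions because $\pi V=0$. The same division into two cases as above shows that
$$|g(e^{-t}r)-g(0)-e^{-t}r\cdot\nabla g(0)|_*\le Ce^{-2t}|g|_*.$$
Hence $\|D_tw_2\|\le Ce^{-2[\psi]t}\|w_2\|$. ∎

## 5. The ansatz for the irrelevant part

**Theorem 6.** *There is $\rho>0$ such that, for all small $\varepsilon$, the ball $|u|<\rho$ in $\mathcal E$ carries a continuous map $Z$ into $\ker\pi$ and a $C^1$ vector field*
$$\beta(u)=Lu+\pi\mathcal N([u],[u])+\beta_3(u)$$
*with*
$$\|Z(u)\|\le C|u|^2,\qquad|\beta_3(u)|\le C|u|^3,\qquad|D\beta_3(u)|\le C|u|^2.$$
*If a solution of $\dot u=\beta(u)$ stays in the ball for all $t\in\mathbb R$, then $[u_t]+Z(u_t)$ is an orbit of the RG flow.*

*Proof.* Choose a smooth map $\theta:\mathcal E\to\mathcal E$ which is the identity on the ball, with $|\theta|\le2\rho$ and $|D\theta|\le C$. Given $u_0$, consider the system
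$$u_t=u_0+\int_0^t\big(Lu_s+\pi\mathcal N(V_s,V_s)\big)ds,\qquad Z=\mathcal K\mathcal N(V,V),\qquad V_t=[\theta(u_t)]+Z_t.$$
Let $\sigma=\frac18$, and work with continuous pairs such that $\|u\|_{[\sigma]}<\infty$ and $\sup_t\|Z_t\|\le\rho$. By (3.3) and Lemma 5, the right hand sides preserve this set. They are Lipschitz with constant $C(\varepsilon+\rho)$ in both $\|\cdot\|_{[\sigma]}$ and $\|\cdot\|_{[2\sigma]}$. For small $\rho$ and $\varepsilon$ there is therefore a unique solution, Lipschitz in $u_0$ in $\|\cdot\|_{[\sigma]}$.

The linearized system is solved by the same contraction. When $u_0$ changes by $\delta u_0$, the increment of the solution minus its linearization solves the linearized system with an inhomogeneity quadratic in the increment. It is therefore $O(|\delta u_0|^2)$ in $\|\cdot\|_{[2\sigma]}$, uniformly in $u_0$. Hence $Z(u_0):=Z_0$ is a $C^1$ function of $u_0$.

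We have $\|V\|_{[\sigma]}\le C|u_0|$ and $\|DV\|_{[\sigma]}\le C$. The equation for $Z$ then gives $\|Z\|_{[2\sigma]}\le C|u_0|^2$ and $\|DZ\|_{[2\sigma]}\le C|u_0|$. This proves the bounds, with $\beta_3=\pi\big(2\mathcal N([u],Z)+\mathcal N(Z,Z)\big)$.

By uniqueness, time translates of solutions are solutions. Thus $Z_t=Z(u_t)$, and $u$ solves an autonomous Lipschitz equation which equals $\dot u=\beta(u)$ in the ball. If $u$ stays in the ball, the system implies (3.4). ∎

These orbits can be reached from local bare interactions.

**Lemma 7.** *Let $V_t$ be an orbit as in Theorem 6, with $\sup_t\|V_t\|$ small. There is a solution $V_t+E_t$, $t\ge0$, whose initial value is local, with*
$$\|E_t\|\le Ce^{-t/8}\sup_s\|V_s\|^2.$$

*Proof.* With $J=2\mathcal N(V,E)+\mathcal N(E,E)$, solve
$$E_t=-U_t\mathcal IV_0+\int_0^tU_{t-s}\mathcal IJ_s\,ds-\int_t^\infty[e^{(t-s)L}\pi J_s]\,ds.$$
Since $2\varepsilon\le\frac1{10}$, Lemma 5 and (3.3) make this a contraction on a small ball of the norm $\sup_{t\ge0}e^{t/8}\|E_t\|$. The sum $V+E$ satisfies (3.4), and $\mathcal I(V_0+E_0)=0$. ∎

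## 6. The one-loop flow

### 6.1 The quadratic term

By Wick's theorem, the Wick coefficients of $Q_G([u],[u])$ are sums of graphs with two vertices, joined by one line $G$ and any number of lines $P$.

Graphs containing a $\zeta$ vertex contribute nothing to $\pi$. With one line, the relevant moment of $\partial G$ or $\partial\partial G$ vanishes. With two lines, the remaining two-point kernel is local and has no derivative.

Angular integration gives
$$\int G\otimes P\,d^2x=b\,(\Pi_+\otimes\Pi_-+\Pi_-\otimes\Pi_+),\qquad b=2\pi\int_0^\infty r^{-2\varepsilon}\varphi\varphi'\,dr.$$
The constant $b$ is continuous in $\varepsilon$, and $b=\pi$ at $\varepsilon=0$. Let $\lambda\vee\lambda$ be the sum over all ways of joining two copies of $\lambda$ by a pair of lines, with the tensor in parentheses. Then
$$\pi\mathcal N([u],[u])=\big(-b\,\lambda\vee\lambda,\ q_\varepsilon(\lambda)\big),\tag{6.1}$$
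where $q_\varepsilon$ is a quadratic map depending continuously on $\varepsilon$.

### 6.2 The choice of symmetry group

The field consists of two species $s=1,2$, with values in $\mathbb R^{M_s}\otimes\mathsf E$. Here $\mathsf E$ is a tensor product of copies of $\mathbb R^2$, indexed by $\alpha=0,1,\dots,\alpha_{\max}$, with real Pauli matrices $\mathsf X_\alpha,\mathsf Z_\alpha$.

Put $T_0^s=\gamma=\mathsf X_0$. For $\alpha\ge1$, let $T^s_\alpha$ be $\mathsf X_\alpha$ times a product of some of the $\mathsf Z_\beta$ with $\beta\le\alpha$. By choosing these factors we can prescribe, independently in each species:

- whether each $T^s_\alpha$ with $\alpha\geq1$ is symmetric or antisymmetric;
- all the signs in $T^s_\alpha T^s_\beta=\eta^s_{\alpha\beta}T^s_\beta T^s_\alpha$ for $\alpha\ne\beta$.

Products of the $T^s_\alpha$ and $\mathsf Z_\alpha$ form a basis $T^s_c$ of the matrices on $\mathsf E$. It is labelled by *charges* $c$ in a group $\mathbb Z_2^{2\alpha_{\max}+2}$ common to both species. Let $e_\alpha$ be the charge of $T^s_\alpha$.

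Each character of this group acts on the basis by signs, and this action is conjugation by a product of Pauli matrices in each species. Let $\mathcal G$ be generated by these pairs of matrices and by $O(M_1)\times O(M_2)$. The commutant of $\mathcal G_0$ is spanned by $1$ and $\gamma$ in each species, so (S) holds.

For an antisymmetric matrix $T$ of species $s$, let $B(T)=\frac12\psi^T(1\otimes T)\psi$. By the first fundamental theorem for the orthogonal group, the invariant real quartic polynomials are
$$v=\tfrac12\sum_c\sum_{s,s'}\frac{h_c^{ss'}}{\sqrt{n_sn_{s'}}}\,B(T^s_c)B(T^{s'}_c),\qquad n_s=M_s\dim\mathsf E.$$
Each $h_c$ is a real symmetric matrix, indexed by the species in which $T_c^s$ is antisymmetric. For $M_s\ge2$ the $h_c$ are independent coordinates, as one sees from the monomials involving two different indices of $\mathbb R^{M_s}$.

Let $T^o=\Pi_+T\Pi_-+\Pi_-T\Pi_+$. For a basis matrix, $(T_c^s)^o=o^s_cT^s_c$, where $o^s_c=1$ for a *mass*, which anticommutes with $\gamma$, and $o^s_c=0$ for a *current*, which commutes with it.

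Write $v=\frac12g^{ab}B_aB_b$, with $B_a=B(T_a)$ and repeated labels summed. Sort the double contractions according to whether the two lines end on the same bilinear at both vertices, at one, or at neither. This gives
$$v\vee v=g^{ab}g^{a'b'}\Big(\tfrac12M_{s(b)}\operatorname{tr}(T_bT^o_{a'})B_aB_{b'}-2B_aB(T_{a'}T_b^oT_{b'})+\tfrac12\sum_\pm(\psi^TT_a\Pi_\pm T_{a'}\psi)(\psi^TT_b\Pi_\mp T_{b'}\psi)\Big).$$
Here $s(b)$ is the species of $T_b$, and products of matrices from different species are zero. The minus sign in the second term comes from the oddness of the propagators. As a check, a single mass on $\mathsf E=\mathbb R^2$ gives the familiar Gross–Neveu factor $M-2$.

Antisymmetric basis matrices square to $-1$. In the coordinates $h$, the vector field $v+v\vee v$ is therefore
$$h_c-h_co_ch_c+2(o_c\Lambda_ch_c+h_co_c\Lambda_c)+\mathrm{box}_c,\qquad\Lambda^s_c=\frac1{n_s}\sum_{c'}\eta^s_{cc'}h^{ss}_{c'}.\tag{6.2}$$
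The matrices $o_c$ and $\Lambda_c$ are diagonal, and $\eta^s_{cc'}$ is the commutation sign of $T^s_c$ and $T^s_{c'}$.

If $h$ is supported on the charges $e_\alpha$ with $\alpha\ge1$, the box term is supported on the charges $e_\alpha+e_\beta$ and $e_\alpha+e_\beta+e_0$. It then has no component along any $e_\alpha$ with $\alpha\geq 1$.

### 6.3 Realizing a given flow

The term *realizes* is defined in Appendix A, which also states the persistence properties (P1) and (P2).

**Proposition 8.** *For all $F$ and $\delta$ as in Theorem 1, the data above can be chosen so that $(v,\zeta)\mapsto(v+v\vee v,\ \zeta/2)$ realizes $F$ within $\delta$, with a map $\varpi$ independent of $\zeta$.*

*Proof.* Give each index $\alpha\ge1$ one of three roles.

- Indices $i$ or $k$, of which there are $n$: a mass in species 1 and a current in species 2.
- Indices $j$, of which there are an even number $J\ge4$: a mass in both species.
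- *Spectators* of species $s$: a mass in species $s$, and a symmetric matrix in the other species.

*Step 1: many components.* Put $M_2=M$ and $M_1=\ell M$. The last two terms of (6.2) are $1/M$ times a vector field independent of $M$. The leading field $(h-hoh,\ \zeta/2)$ vanishes on the manifold where $\zeta=0$,
$$h_i=\begin{pmatrix}1&\sqrt{X_i}\\\sqrt{X_i}&X_i\end{pmatrix},\qquad h_j=\begin{pmatrix}1-Y_j&\sqrt{Y_j(1-Y_j)}\\\sqrt{Y_j(1-Y_j)}&Y_j\end{pmatrix},$$
$h=1$ for spectators, and $h_c=0$ for all other charges. Here $X_i>0$ and $0<Y_j<1$.

The linearization is block diagonal in the charges. It has eigenvalues $-1,0,1$ in each block $i$ or $j$, and $\pm1$ or $\frac12$ elsewhere. So (P2) applies.

In block $i$ the ratio $h^{12}/h^{11}$ is conserved by the leading field, and the perturbation changes its logarithm at the rate $-2\Lambda^1_i$. In block $j$ the tangential part of the perturbation is $2h\Lambda(1-h)+2(1-h)\Lambda h$. The reduced flow is therefore
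$$\dot X_i=-4X_i\Lambda^1_i,\qquad\dot Y_j=4Y_j(1-Y_j)(\Lambda_j^2-\Lambda^1_j).\tag{6.3}$$
Rescaling time by $n_2$, we may take $n_2=1$ and $n_1=\ell$ in these formulas.

*Step 2: a large ratio $\ell$.* Take $\eta^2_{jj'}=-1$ for $j\ne j'$. Take $J/2-1$ spectators of species 2, all commuting with the $T^2_j$. Then
$$\Lambda^2_j=2Y_j-\sum_{j'}Y_{j'}+\sum_k\eta^2_{jk}X_k+\tfrac12J-1.$$
Arrange the indices $j$ in pairs, so that the sign vectors $(\eta^1_{ij})_i$ and $(\eta^2_{jk})_k$ both change sign within each pair. At $1/\ell=0$ the field (6.3) then vanishes on
$$Y_j=\tfrac12-\tfrac12\sum_k\eta^2_{jk}X_k,\qquad\sum_kX_k<1.$$
Its linearization in $Y$ is a positive diagonal matrix times the invertible symmetric matrix $2I-\mathbf 1\mathbf 1^T$. The eigenvalues are thus real and nonzero, and (P2) applies again. The reduced flow is
$$\dot X_i=-4X_i\big(a_i+(AX)_i\big),\qquad A_{ik}=\tfrac12\sum_j\eta^1_{ij}\eta^2_{jk}.\tag{6.4}$$
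The constant $a_i$ is $\sum_k\eta^1_{ik}$ plus a sum of signs, one for each spectator of species 1.

*Step 3: the signs.* Each pair of indices $j$ adds an arbitrary rank one matrix of signs to $A$. Plus or minus four times a matrix unit is a sum of four such matrices. So $A$ can be any matrix with entries in $4\mathbb Z$. With enough spectators, $a$ can be brought within $1$ of any given vector in each component.

By Proposition 12, some system $\dot X'_i=X'_i(a^*+A^*X')_i$ realizes $F$ within $\delta$. Choose $a=-Ka^*+O(1)$ and $A=-K^2A^*+O(1)$, and put $X=X'/K$. As $K\to\infty$, (6.4) divided by $4K$ converges to this system in $C^1$ on bounded sets, and $\sum X_k<1$ on the relevant set.

Now fix $K$ by (P1), then $\ell$ by (P2), and then $M$ by (P2). In the last step the projection onto the manifold of zeros can be taken independent of $\zeta$. ∎

## 7. Correlation functions and reflection positivity

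### 7.1 The infrared limit

For smooth functions $\phi_i$ of one point with finite norm (3.1), let $\phi^{(t)}_i=e^{[\psi]t}\phi_i(e^t\cdot)$. For an index set $I$ with $k$ elements, write $\phi_I=\bigotimes_{i\in I}\phi_i$.

**Lemma 9.** *Let $V_t$, $t\ge0$, be a solution, not necessarily translation invariant. Suppose that $\sup_nn^3(4\kappa)^n\|V_t\|_n\le\rho$ for $p=7$ and $\omega=1$, with $\rho$ small. Then $\Gamma_k[\phi_I]$ exists, and*
$$\big|\Gamma_k[\phi_I]-V_{t,k}[\phi_I^{(t)}]\big|\le C_\phi\,\rho\,e^{-t/4},\qquad\big|\Gamma_k[\phi_I]-w_k(V_0)[\phi_I]\big|\le C_\phi\,\rho^2.$$
*The constant $C_\phi$ depends only on $k$ and on the norms $|\phi_i|$.*

*Proof.* Let $K^I_t$ be the $k$-th derivative of $V_t$ in the directions $\phi_i^{(t)}$, including its constant term. Equation (1.1) commutes with shifts of the field. So $K^I$ satisfies (3.4) with the nonlinearity replaced by
$$J^I=2\mathcal N(V,K^I)+\sum\pm\mathcal N(K^{I'},K^{I\setminus I'}),$$
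where the sum is over nonempty proper subsets $I'$.

Define seminorms $\|K\|^\infty_n$ as before, but with the test function norm $\sup\bar f$. The proof of Lemma 4(b) now gives $\|U_tK\|_n^\infty\le e^{-n[\psi]t}\|K\|^\infty_n$. Lemma 4(a) holds for both kinds of terms in $J^I$, if a factor $K$ is always applied last.

The quantity $d^I(t)=\sup_{n\ge1}n^3(3\kappa)^n\|K^I_t\|^\infty_n$ is locally bounded, and $d^I(0)\le C_\phi\rho$. For $D^I=\sup_{t\le T}e^{t/4}d^I(t)$ we obtain
$$D^I\le d^I(0)+C\rho D^I+C\sum D^{I'}D^{I\setminus I'},$$
with $C$ independent of $I$ and $T$. By induction on $k$, $d^I(t)\le C_\phi\rho e^{-t/4}$.

The number $\langle K_t^I(\xi_\infty)\rangle$ is unchanged by the linear flow. Its derivative is therefore $\langle J_t^I(\xi_\infty)\rangle=O(\rho^2e^{-t/4})$. By the Taylor formula in the proof of Lemma 4(c), it differs from $K^I_t(0)$ by $O(d^I(t))$. Both bounds follow. ∎

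### 7.2 Cutting the interaction

For $L\ge1$ let $B_t=e^{-t}[-L,L]^2$, $\chi_t=\varrho*1_{B_t}$ and $\mu_t=\min(1,Le^{-t})$. Let $\chi'_t$ be defined like $\chi_t$, with $\varrho$ replaced by $-(2+x\cdot\nabla)\varrho$. It is the scale derivative of the unscaled cutoff, and it is supported within distance one of $\partial B_t$.

Multiplying one argument of $f$ by $\chi_t$ or $\chi'_t$ multiplies $\bar f$ by at most $C_1\mu_t$, where $C_1\ge1$ depends only on $\varrho$. I fix $R=10\kappa C_1$.

Let $\theta_+$ be a smooth real function of $x^0$ which vanishes for $x^0\le2$ and equals one for $x^0\ge3$. Let $\theta_-$ be its reflection. For a set $\mathsf S$ put $\omega^{\mathsf S}=(1+\operatorname{dist}(\cdot,\mathsf S))^{-3}$, and let
$$\omega_t=e^{-t/4}\,\omega^{B_t\cap\{x^0=0\}}+\mu_t^{1/4}\,\omega^{\partial B_t}.$$

**Lemma 10.** *Let $V_t\in\mathcal X$, $t\ge0$, be a solution with $V_0$ local and $\|V_t\|\le\rho$ small. There is a solution $V^L_t(\psi)=V_t(\chi_t\psi)+K_t(\psi)$ with initial value*
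$$V_0^L(\psi)=V_0(\theta_+\chi_0\psi)+V_0(\theta_-\chi_0\psi),\tag{7.1}$$
*such that $\sup_nn^3(4\kappa)^n\|K_t\|_n\le C\rho$ for $p=7$ and $\omega=\omega_t$. The constant is independent of $t$ and $L$.*

*Proof.* Write $\|\cdot\|_{(t)}$ for this norm, and $\|\cdot\|'_{(t)}$ for its version with $n^2$.

*Sources.* Since $V_0$ is local, $K_0$ is a local potential supported near $B_0\cap\{x^0=0\}$. Hence $\|K_0\|_{(0)}\le C\rho$.

The curve $\tilde V_t=V_t(\chi_t\,\cdot)$ solves the flow equation up to an error $J_t$. In each term of $J_t$, either one external argument carries $\chi_t'$, or the contraction carries $(\chi_t\otimes\chi_t-1)G$. All other external arguments carry $\chi_t$.

On the support of such a term, the distance from $x_1$ to $\partial B_t$ is at most two plus the diameter of the set of all the points involved. Three of the ten powers of the weight therefore produce a factor $\omega^{\partial B_t}(x_1)$. So the $n$-th kernel of $J_t$ has norm at most $C\rho n^2(C_1/R)^n$ for $(p,\omega)=(7,\omega_t)$. By (3.2), $\|J_t\|'_{(t)}\le C\rho$. Likewise $\tilde V_t$ is $O(\rho)$ for $(p,\omega)=(10,1)$ and radius $4\kappa$.

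*Products.* The proof of Lemma 4(a) gives
$$\|\mathcal N(\tilde V_t,K)\|'_{(t)}\le C\rho\|K\|_{(t)},\qquad\|\mathcal N(K,K')\|'_{(t)}\le C\|K\|_{(t)}\|K'\|_{(t)}.$$
For the second bound use $\omega_t\le2$. In the first, if $x_1$ belongs to $\tilde V_t$, move the weight to $x_1$ using $\omega_t(y')\le(1+|y-y'|)^3\omega_t(y)$. The cost is absorbed by $G$ and by the three spare powers in the norm of $\tilde V_t$.

*Scaling.* Let $\mathsf f(y)$ be the supremum appearing in (3.1). Then $\mathsf f(y)\le C\int_{|y'-y|\le2}\mathsf f(y')\,dy'$. If $\mathsf S$ is a union of at most four segments and $r\ge0$, then
$$\int_{|y-e^ry'|\le2e^r}\omega^{\mathsf S}(y)\,dy\le Ce^r\omega^{e^{-r}\mathsf S}(y').$$
To see this, bound the integral by that along lines when $y'$ is within distance $4$ of $e^{-r}\mathsf S$, and use the pointwise bound otherwise. It follows that
$$\int\omega_s(y)\,\mathsf f(e^{-r}y)\,dy\le Ce^{5r/4}\int\omega_{s+r}\,\mathsf f .\tag{7.2}$$
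For $n\ge3$, the semigroup $U_r$ thus contracts the $n$-th seminorm, from weight $\omega_s$ to weight $\omega_{s+r}$, by $Ce^{(5/4-n/2)r}\le Ce^{-nr/12}$.

For $w_2$ we need one more factor $e^{-r}$. Put $g(x)=f(e^{-r}x,e^{-r}x)$. By (S), the kernel is antisymmetric in its points, so
$$w_2[f_r]=w_2[\mathcal Rf_r]+\tfrac12w_2[g(x_1)-g(x_2)].$$
The first test function gains $e^{-r}$ by (4.1). For the second, the mean value theorem bounds the supremum in (3.1) by
$$Ce^{-r}\int(1+|y-y'|)^{-6}\,\mathsf f(e^{-r}y')\,dy'.$$
Since $\int\omega_s(y)(1+|y-y'|)^{-6}dy\le C\omega_s(y')$, (7.2) applies to this term too. Thus $w_2$ contracts by $Ce^{-3r/4}$. Lemma 4(c) then controls the seminorms with $n=1,2$.

These estimates show that
$$K_t=U_tK_0+\int_0^tU_{t-s}\big(2\mathcal N(\tilde V_s,K_s)+\mathcal N(K_s,K_s)-J_s\big)ds$$
is a contraction on the $\mathcal G_0$-invariant curves with $\sup_t\|K_t\|_{(t)}\le C\rho$. ∎

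### 7.3 Positivity

**Proposition 11.** *Let $\varepsilon>0$, and let $V_t$, $t\in\mathbb R$, be an orbit from Theorem 6 with $\sup_t\|V_t\|$ small. Its Schwinger functions are limits of normalized functional integrals with interactions (7.1), and they are reflection positive.*

*Proof.* *Finite volume.* The weight $\omega_t$ is integrable and $\chi_t$ has compact support. So the kernels of $V^L_t$ act on all test functions with $\sup\bar f<\infty$, with norms at most $C_Le^{-t/4}(4\kappa)^{-n}$. Hence $e^{-V_t^L}$ is a power series converging up to radius $4\kappa$. The constant term discarded in (1.1) has derivative $\dot E_t=V^L_{t,2}[G]$, which is integrable on $[0,\infty)$.

In unscaled variables, $e^{-E_t-\mathcal V_t^L}$ solves the linear equation $\partial_t=\Delta_{G_t}$. Its Gaussian convolution with the covariance $\int_t^{t'}G_s\,ds$ converges by Lemma 3, and is independent of $t\le t'$. Letting $t'\to\infty$ and shifting the Gaussian field, we find
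$$\mathbb E\big[e^{\psi(f)}e^{-V_0^L(\varrho*\psi)}\big]=e^{-E_\infty}\,\mathbb E[e^{\psi(f)}]\exp\Big(-\sum_k\Gamma^L_k[(\varrho*\phi)^{\otimes k}]\Big).\tag{7.3}$$

By (7.1), $V_0^L(\varrho*\psi)=W+\Theta W$, where $W$ is even and involves only fields in $x^0\ge1$. Therefore
$$\mathbb E[A\,\Theta A\,e^{-W-\Theta W}]=\mathbb E[Ae^{-W}\,\Theta(Ae^{-W})]\ge0.$$
Taking $A=1$ shows that the nonzero number $e^{-E_\infty}$ is positive. So the normalized functional is reflection positive.

*Removing the cutoffs.* Apply Lemma 7 to the orbit starting at time $-T$, and apply Lemma 10 to the resulting solution with $L=e^{2T}$. Dilate so that the initial time is again $-T$. This preserves $\mathbb E$ and reflection positivity. Call the resulting solution $V^{(T)}_t$, $t\ge-T$.

For $t\ge0$ these solutions satisfy the hypothesis of Lemma 9 uniformly in $T$. For fixed $t$, as $T\to\infty$:

- the correction from Lemma 7 tends to zero in norm;
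- the cutoff $\chi_{T+t}$ tends to one locally;
- the weight $\omega_{T+t}$ tends to zero pointwise and boundedly;
- the mollified source in (7.3) tends to $\phi$ in norm.

By dominated convergence, $V^{(T)}_{t,k}$ evaluated on the rescaled sources tends to $V_{t,k}[\phi_I^{(t)}]$. The first bound of Lemma 9 is uniform in $T$, so it allows the limits $T\to\infty$ and $t\to\infty$ to be exchanged. The normalized functionals (7.3) thus converge to (2.2), and positivity passes to the limit. ∎

## 8. Conclusions

*Proof of Theorem 1.* Apply Proposition 8 to $-F$. In the equation $\dot u=\beta(u)$, substitute $\lambda=(2\varepsilon/b)\tilde v$ and $\zeta=K\varepsilon\tilde\zeta$, and use $2\varepsilon t$ as the time. By Theorem 6 and (6.1), as $\varepsilon\to0$ the vector field converges in $C^1$ on bounded sets to
$$\Big(-\tilde v-\tilde v\vee\tilde v,\ \ -\tfrac12\tilde\zeta+\frac{2}{K\pi^2}\,q_0(\tilde v)\Big).$$
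By (P1), this limit realizes $F$ within $\delta$ once $K$ is large. By (P1) again, so does the exact field for small $\varepsilon$.

Its invariant manifold is parametrized by $\mathcal M$ through $\varpi$, say by $m\mapsto u(m)$, with $u(m)=O(\varepsilon)$. The induced vector field defines $F_\varepsilon$ and $c$. Setting $V(m)=[u(m)]+Z(u(m))$ proves item 1.

Lemma 9 gives the existence of $\Gamma^m_k$. Its first bound gives continuity in $m$. Translation invariance and covariance under dilations follow from the definition of $\Gamma_k$ as a limit along the orbit. This proves item 2, and item 3 is Proposition 11.

The second bound of Lemma 9, with $\|Z\|=O(\varepsilon^2)$, shows that $\Gamma^m_4$ is the kernel of $[\lambda(m),0]$ up to $O(\varepsilon^2)$. The invariant manifolds converge as $\varepsilon\to0$, so $\lambda(m)/\varepsilon$ has a uniform limit $v(m)$. This limit is injective because $\varpi$ does not depend on $\zeta$. This proves item 4. ∎

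*Proof of Corollary 2.* Every $\phi$ with $\hat\phi\in C_c^\infty(\mathbb R^2\setminus\{0\})$ arises from an allowed $f$ in (2.2), and such functions distinguish local quartic potentials. By item 4, any two given points of $\mathcal M$ therefore have different Schwinger functions when $\varepsilon$ is small.

For the first assertion take $\mathcal M$ to be a circle. For the second take the suspension of a hyperbolic automorphism of the two-torus, and use the $C^1$ structural stability of Anosov flows. The last assertion follows because no function can decrease strictly along a periodic orbit. ∎

The motion is not a field rotation in disguise, unlike the cycles of [FGS]. Suppose that the derivative of $S^{m_t}$ were given by an infinitesimal rotation commuting with $\gamma$. Both $S^{m_t}$ and its derivative are invariant under $\mathcal G_0$, so the generator could be replaced by its average over $\mathcal G_0$. That average is antisymmetric and commutes with $\mathcal G_0$, so it vanishes by (S).

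The result has three limitations. The number of components is large. The invariant manifolds have unstable directions, so finitely many bare couplings must be tuned, as at a multicritical point. Finally, the free part is long range. The one-loop mechanism is already present at $\varepsilon=0$, where the theory is strictly local, but I have not shown that it produces bounded recurrent orbits there.

## Appendix A. Normally hyperbolic manifolds and Lotka–Volterra systems

A compact invariant $C^1$ manifold $\Sigma$ of a vector field is *normally hyperbolic* if its normal directions split into two invariant parts which contract and expand, respectively, at exponential rates dominating those along $\Sigma$.

I say that a $C^1$ vector field $\mathcal Y$ *realizes $F$ within $\delta$* if there are such a manifold $\Sigma$, a constant $c'>0$, and a smooth map $\varpi$ from a neighbourhood of $\Sigma$ to $\mathcal M$, such that $\varpi|_\Sigma$ is a diffeomorphism and
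$$\|c'\,\varpi_*(\mathcal Y|_\Sigma)-F\|_{C^1}<\delta.$$
I use two classical facts.

**(P1)** A normally hyperbolic manifold persists under $C^1$-small perturbations of the vector field, and varies continuously in $C^1$ [Fe1, HPS]. Hence realizing $F$ within $\delta$ is a $C^1$-open condition, with the same $\varpi$ and $c'$.

**(P2)** Let $\mathcal Y_0,\mathcal Y_1$ be smooth, and let $\mathcal S$ be a manifold of zeros of $\mathcal Y_0$ on which $D\mathcal Y_0$ has exactly $\dim\mathcal S$ eigenvalues on the imaginary axis. The *reduced field* is the projection of $\mathcal Y_1$ to $T\mathcal S$ along the range of $D\mathcal Y_0$. If it realizes $F$ within $\delta$, then so does $\mathcal Y_0+\mu\mathcal Y_1$ for small $\mu>0$.

This is a consequence of Fenichel's theorem [Fe2, Sz]. Near a compact part of $\mathcal S$ there is a locally invariant manifold whose normal rates are bounded away from zero. The field on it is $\mu$ times the reduced field, up to $O(\mu^2)$ in $C^1$. One applies (P1) inside this manifold, where all rates are $O(\mu)$.

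**Proposition 12.** *For all $F$ and $\delta$ as in Theorem 1, some system $\dot X_i=X_i(a+AX)_i$ on a positive orthant realizes $F$ within $\delta$.*

*Proof.* *Step 1: a vector field which is also an embedding.* Embed $\mathcal M$ in $\mathbb R^d$ with tubular projection $\varpi$. Extend $F$ as $F(\varpi x)-K_0(x-\varpi x)$, with $K_0$ so large that $\mathcal M$ is normally attracting.

Since $F\ne0$, the linear map $H(x)y=F(x)\otimes y+y\otimes F(x)$ is injective. Let $H^+(x)$ be a smooth left inverse. For $\mathbf x=(x,w)\in\mathbb R^d\times\mathbb R^{d^2}$ put $e=w-x\otimes x$, and define a vector field $\tilde F$ by
$$\dot x=F(x)-K^2H^+(x)e,\qquad\dot e=-2Ke.$$
For large $K$, the manifold $\Sigma_0=\{x\in\mathcal M,\ e=0\}$ is normally attracting and carries the flow of $F$.

On $\Sigma_0$, the Jacobian of $\tilde F$ in the coordinates $(x,w)$ is conjugate to
$$\begin{pmatrix}DF&-K^2H^+\\H&-2K\end{pmatrix},\qquad\text{and hence to}\qquad K\begin{pmatrix}0&-H^+\\H&-2\end{pmatrix}+O(1).$$
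The last matrix has only the eigenvalues $-1$ and $-2$. So for large $K$ the spectrum of $D\tilde F$ lies in the open left half plane.

On $\Sigma_0$ we have $\tilde F=(F(x),H(x)x)$. Since $H(x)$ is injective and is determined by the vector $F(x)$, this value determines $x$. Thus $\tilde F$ is a diffeomorphism from a neighbourhood of $\Sigma_0$ onto an open set.

*Step 2: a Hessian form.* Adjoin the equation $\dot{\mathbf p}=K'D\tilde F(\mathbf x)^T\mathbf p$. Let $\mathsf P(\mathbf x)>0$ solve $D\tilde F\,\mathsf P+\mathsf P\,D\tilde F^T=-1$. Then the derivative of $\mathbf p^T\mathsf P\mathbf p$ is at most $(C-K')|\mathbf p|^2$. So $\Sigma_0\times\{0\}$ is normally attracting for large $K'$.

Use the coordinates $\mathbf z=(z_1,z_2)=(\tilde F(\mathbf x),D\tilde F(\mathbf x)^T\mathbf p)$, and let $\Phi=z_2\cdot\tilde F^{-1}(z_1)$. Then $\nabla\Phi=(\mathbf p,\mathbf x)$, and its time derivative is $(K'z_2,z_1)$. The system therefore reads
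$$\nabla^2\Phi(\mathbf z)\,\dot{\mathbf z}=\mathsf J\mathbf z,\tag{A.1}$$
with a constant matrix $\mathsf J$ and an invertible Hessian.

*Step 3: approximation.* Fix a ball containing the invariant manifold. Consider the span of the functions $X\log X$, where $X$ is affine and positive on the closed ball. Differentiating $(1+sl)\log(1+sl)$ at $s=0$ shows that its $C^3$ closure contains $l^k$ for every linear form $l$ and every $k\ge2$. So it contains all polynomials, modulo affine functions.

A real coefficient can be absorbed into $X$ at the cost of an affine term. By (P1) we may thus assume that
$$\Phi=\sum_\alpha X_\alpha\log|X_\alpha|,\qquad X=X^0+\mathsf L\mathbf z,$$
where no $X_\alpha$ vanishes on the ball. With $\mathsf D=\operatorname{diag}X$, the Hessian is $\mathsf L^T\mathsf D^{-1}\mathsf L$. It is invertible near the invariant manifold, so $\mathsf L$ is injective.

*Step 4: the Lotka–Volterra system.* Let $A_0$ be the orthogonal projection onto $(\operatorname{ran}\mathsf L)^\perp$, and choose $A_1$ with $\mathsf L^TA_1\mathsf L=\mathsf J$. Consider
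$$\dot X=\operatorname{diag}(X)\,(A_0+\mu A_1)(X-X^0).$$
At $\mu=0$ this field vanishes on $X^0+\operatorname{ran}\mathsf L$, with linearization $\mathsf DA_0$. The nonzero eigenvalues of $\mathsf DA_0$ are those of the symmetric matrix $A_0\mathsf DA_0$, so they are real.

That matrix is invertible on $(\operatorname{ran}\mathsf L)^\perp$. Indeed, if $y\perp\operatorname{ran}\mathsf L$ and $\mathsf Dy=\mathsf Ly'$, then $\mathsf L^T\mathsf D^{-1}\mathsf Ly'=0$, so $y'=0$ and $y=0$. Hence (P2) applies.

The map $\mathsf L^T\mathsf D^{-1}$ annihilates the range of the linearization, and applying it shows that the reduced flow is (A.1). Finally, replacing each $X_\alpha$ by $|X_\alpha|$ changes only the signs of some columns of the matrix, and gives a system on the positive orthant. ∎
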